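\documentclass{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Ex}[Theorem]{Example}
\newtheorem{Que}[Theorem]{Question}
\newtheorem*{Que*}{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\eorb}{e_{\mathrm{orb}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
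\DeclareMathOperator{\res}{res}

\title{Reflexive symmetric differentials on log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a complex log canonical pair, of any dimension and with arbitrary rational coefficients, the sections of all reflexive symmetric and tensor powers of the sheaf of logarithmic differentials extend to a log resolution with logarithmic poles. For tensor powers this property characterizes log canonical pairs. For symmetric powers it does so only in dimension two. This settles a problem of Langer. The same method shows that the local orbifold Euler number of a log canonical surface pair is one quarter of the normalized volume at a klt point and $0$ at any other point, as conjectured by de Borbon, Spotti and Li.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal complex variety, and let $f:Y\to X$ be a resolution whose exceptional set is a simple normal crossing divisor $E$. A section of the reflexive hull $(\Omega^p_X)^{**}$ is a $p$-form on the smooth locus of $X$, and its pull-back to $Y$ may have poles along $E$. Greb, Kebekus, Kov\'acs and Peternell \cite{GKKP11} proved that these poles are at worst logarithmic if $X$ is log canonical, and that there are none if $X$ is klt. Kebekus and Schnell \cite{KS21} extended the second statement to rational singularities, and N\'u\~nez \cite{Nun24} treated adapted forms on klt orbifolds.

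Much less is known about the reflexive symmetric powers $(\Sym^m\Omega_X)^{**}$, to which the Hodge theoretic tools of these papers do not apply. Here poles occur already for the singularity $\CC^2/\pm1$. The invariant tensor $du^2$ equals $dt^2/4t$, where $t=u^2$ is a local equation of the exceptional curve. For quotient surface singularities the poles are logarithmic, as Miyaoka \cite{Miy84} showed.

Langer \cite{Lan03} studied this property for pairs $(X,D)$ of any dimension, where $D$ has rational coefficients in $[0,1]$. The logarithmic differentials of such a pair form a sheaf $\Omega_\pi(X,D)$ on a suitable finite cover $\pi:X'\to X$. He called $(X,D)$ \emph{$1$-log canonical} if the sections of all reflexive symmetric powers of this sheaf extend with logarithmic poles (Definition \ref{def1lc}), and he asked the following.

\begin{Que*}[{\cite[Problem 4.7]{Lan03}}]
Is a pair log canonical if and only if it is $1$-log canonical for all covers?
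\end{Que*}

Langer proved the ``if'' part for surfaces. He proved the ``only if'' part when $\Omega_\pi(X,D)$ is locally free, and for surface pairs whose boundary is dominated by a log canonical boundary with standard coefficients. Graf \cite{Gra15} later dealt with powers of rank one subsheaves of $\Omega^p$, in his proof of Bogomolov--Sommese vanishing for log canonical pairs. To our knowledge the ``only if'' part has remained open, both for general surface pairs and, in higher dimension, for $D=0$.

Reflexive symmetric powers also appear in the work of Brenner and Caminata \cite{BC17} on the symmetric signature. They measure a singularity by all the modules $(\Sym^m\Omega_X)^{**}$ at once. To control these modules they pass to a finite cover or to a projective curve, where semistability limits the line bundles that can occur in a symmetric power. In their example of the cone over an elliptic curve, the differentials correspond to a twist of a self-extension of the structure sheaf, which is semistable of degree $0$. We show that a weak form of this picture persists at every log canonical singularity, on suitable curves in the exceptional divisors. A pole which is worse than logarithmic would produce a positive line bundle inside a tensor power that cannot contain one. We obtain the following (Theorem \ref{mainthm} and Corollary \ref{corlanger}).

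\begin{Theorem*}
Let $(X,D)$ be a log canonical pair. Then the sections of all reflexive tensor powers and all reflexive symmetric powers of $\Omega_\pi(X,D)$ extend with logarithmic poles, for every log resolution and every adapted cover $\pi$. In particular, if $X$ is log canonical, then for all $m\geq0$
\[
f_*\big(\Omega_Y(\log E)^{\otimes m}\big)=(\Omega_X^{\otimes m})^{**},\qquad
f_*\Sym^m\Omega_Y(\log E)=(\Sym^m\Omega_X)^{**}.
\]
\end{Theorem*}

For tensor powers the converse holds whenever $K_X+D$ is $\QQ$-Cartier (Corollary \ref{corchar}). For symmetric powers it fails in every dimension at least three (Example \ref{excone}). This completes the answer to Langer's question.

On a surface, the growth of the cohomology of the same symmetric powers defines the \emph{local orbifold Euler number} $\eorb(x;X,D)$. It is the local term in Langer's Bogomolov--Miyaoka--Yau inequality \cite[Theorem 0.1]{Lan03}. It equals $1/|G|$ for a quotient singularity and $0$ for the cone over an elliptic curve, which agrees with the values of the differential symmetric signature found in \cite{BC17}. De Borbon and Spotti \cite{BS23} and Li \cite[Conjecture 1.5]{Li18} conjectured that for a log canonical pair
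\[
\eorb(x;X,D)=\begin{cases}\frac14\hvol(x,X,D)&\text{if $(X,D)$ is klt at $x$,}\\ 0&\text{otherwise,}\end{cases}
\]
where $\hvol$ is the normalized volume. Building on computations of Wahl \cite{Wah93} and Langer, Li proved this for log Fano and log Calabi--Yau cones. We prove it in general (Theorem \ref{thmeuler}).

The main new tool for both results is an adjunction inequality for tensors (Proposition \ref{propadj}). It requires no transversality between the components of the boundary. We combine it with the semipositivity theorem of Campana and P\u{a}un \cite{CP19}. The idea of treating the exceptional divisors one at a time along a minimal model program is taken from \cite{GKKP11} and \cite{Gra15}.

In Section \ref{sec1} we recall Langer's definitions and translate them into statements about rational tensors. Section \ref{sec2} contains the adjunction inequality. The extension theorem is proved in Section \ref{sec3}, and the formula for the Euler number in Section \ref{sec4}.

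\section{Logarithmic differentials and reflexive tensors}\label{sec1}

\subsection{Logarithmic differentials}
All varieties are quasi-projective over $\CC$. A \emph{pair} $(X,D)$ consists of a normal variety $X$ and a $\QQ$-divisor $D$ with coefficients in $[0,1]$. We write $n=\dim X$ and $K=\CC(X)$. If $f:Y\to X$ is proper and birational with $Y$ normal, then $D_Y$ denotes the sum of the strict transform of $D$ and of all exceptional prime divisors. When $K_X+D$ is $\QQ$-Cartier we write
\[
K_Y+D_Y=f^*(K_X+D)+\sum_E a(E)E.
\]
The pair is \emph{log canonical} if $a(E)\geq0$ for every exceptional divisor $E$ over $X$. For klt, plt and dlt pairs we follow \cite{Kol13}.

Let $S$ be a prime divisor on $X$. By \emph{coordinates along $S$} we mean a uniformizer $t$ of $\OO_{X,S}$ together with lifts $z_2,\dots,z_n\in\OO_{X,S}$ of a transcendence basis of $\CC(S)$. Their differentials form a basis of $\Omega_X$ at the generic point of $S$.

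\begin{Def}[Langer, \cite{Lan03}]
A finite surjective morphism $\pi:X'\to X$ with $X'$ normal is \emph{adapted} if $\pi^*D$ is integral. In this case $\Omega_\pi(X,D)$ is the reflexive sheaf on $X'$ which has the basis
\[
t^{-b}dt,\ dz_2,\dots,dz_n
\]
above the generic point of each prime divisor $S$. Here $b$ is the coefficient of $S$ in $D$, and $t^b$ stands for a local equation of $\pi^*(bS)$.
\end{Def}

The definition does not depend on the coordinates, because $0\leq b\leq1$.

\begin{Rem}\label{remkawamata}
Let $X$ be smooth and let $D$ have simple normal crossing support. By \cite[Theorem 1-1-1]{KMM87} there is an adapted Galois cover with $X'$ smooth, on which the components of $D$ have smooth reduced preimages. Its ramification indices along these components can be made as divisible as we like. We call it a \emph{Kawamata cover}. Then $\Omega_\pi(X,D)$ is locally free with determinant $\OO(\pi^*(K_X+D))$. If $D=\sum b_i\{y_i=0\}$ in local coordinates, the forms $y_i^{-b_i}dy_i$ are a local basis.
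\end{Rem}

\begin{Def}[Langer, \cite{Lan03}]\label{def1lc}
Let $f:Y\to X$ be a log resolution and let $\pi:X'\to X$ be adapted. Let $Y'$ be the normalization of $Y$ in $\CC(X')$, with the induced maps $\pi':Y'\to Y$ and $g:Y'\to X'$. These data are called a \emph{square}. The pair $(X,D)$ is \emph{$1$-log canonical} for this square if
\[
g_*\big(\Sym^m\Omega_{\pi'}(Y,D_Y)\big)^{**}=\big(\Sym^m\Omega_\pi(X,D)\big)^{**}\quad\text{for all }m\geq0.
\]
\end{Def}

\subsection{The divisor of a tensor}
A \emph{rational tensor} is a non-zero element $\omega$ of $\Omega_K^{\otimes m}$ for some $m\geq0$, where $\Omega_K=\Omega_{K/\CC}$. We identify symmetric and exterior powers with subspaces of tensor powers. Given coordinates along $S$, write $\omega=\sum_I c_Ie_I$, where $c_I\in K$ and the $e_I$ are the tensor products of $dt,dz_2,\dots,dz_n$. Let $|I|$ be the number of factors $dt$ in $e_I$.

\begin{Def}
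For a rational number $b\in[0,1]$ we set
\begin{equation}\label{eqnu}
\nu_{S,b}(\omega):=\min_I\big(\ord_S(c_I)+b|I|\big).
\end{equation}
The \emph{divisor of $\omega$ on the pair} $(X,D)$, with $D=\sum b_SS$, is the $\QQ$-divisor
\[
\Div_D\omega:=\sum_S\nu_{S,b_S}(\omega)\,S.
\]
\end{Def}

For an adapted cover $\pi$, the pull-back $\pi^*\Div_D\omega$ is the divisor of zeros and poles of $\omega$ as a rational section of $(\Omega_\pi(X,D)^{\otimes m})^{**}$. So \eqref{eqnu} depends only on $b$ and on the valuation $\ord_S$.

\begin{Rem}\label{remdiv}
The following facts are immediate from \eqref{eqnu}.
\begin{enumerate}
\item $\Div_D(\omega\otimes\omega')=\Div_D\omega+\Div_D\omega'$, and $\Div_D\varphi=\Div\varphi$ for $\varphi\in K^\times$.
\item If $D\leq D'$, then $\Div_D\omega\leq\Div_{D'}\omega$.
\item $f_*\Div_{D_Y}\omega=\Div_D\omega$ for $f:Y\to X$ proper and birational.
\item If $\theta$ is a rational $n$-form, then $\Div_D\theta=\Div\theta+D$.
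\end{enumerate}
\end{Rem}

\begin{Def}
We say that \emph{tensors extend} on $(X,D)$ if the following holds for every open set $U\subseteq X$ and every rational tensor $\omega$: if $\Div_D\omega\geq0$ on $U$, then $\nu_{E,1}(\omega)\geq0$ for every exceptional divisor $E$ over $U$. If this holds for symmetric $\omega$, we say that \emph{symmetric tensors extend}.
\end{Def}

The next lemma allows us to forget about the cover.

\begin{Lemma}\label{lemdescent}
If symmetric tensors extend on $(X,D)$, then $(X,D)$ is $1$-log canonical for all squares. If tensors extend, then the equality of Definition \ref{def1lc} also holds with tensor powers in place of symmetric powers.
\end{Lemma}

\begin{proof}
We begin with tensor powers. The inclusion $\subseteq$ is clear. Let $U\subseteq X$ be affine, and let $\omega$ be a section of $(\Omega_\pi(X,D)^{\otimes m})^{**}$ over $\pi^{-1}(U)$. Let $L$ be a Galois closure of $\CC(X')$ over $K$, and set $V=\Omega_K^{\otimes m}$. We view $\omega$ in $L\otimes_KV$.

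For a valuation $w$ of $L$ which extends $\ord_S$, formula \eqref{eqnu} defines a function $\nu_{w,b}$ on $L\otimes_KV$. It extends to a monomial valuation of the polynomial ring $\Sym(L\otimes_KV)$. In this ring let $s_j$ be the $j$-th elementary symmetric function of the Galois conjugates of $\omega$. Then $s_j\in\Sym^jV\subseteq\Omega_K^{\otimes mj}$, and this inclusion preserves the orders \eqref{eqnu}.

The conjugates of $\omega$ have non-negative order above every prime divisor of $U$. So each non-zero $s_j$ satisfies $\Div_Ds_j\geq0$ on $U$. By assumption $\nu_{E,1}(s_j)\geq0$ for every exceptional divisor $E$ over $U$. Since $\omega$ is a root of a monic polynomial with coefficients $\pm s_j$, we get $\nu_{w,1}(\omega)\geq0$ for every $w$ above $E$. Thus $\omega$ is a section of $(\Omega_{\pi'}(Y,D_Y)^{\otimes m})^{**}$.

For symmetric powers we argue in the same way in the ring $\Sym(L\otimes_K\Omega_K)$. The $s_j$ are then symmetric tensors.
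\end{proof}

\section{Adjunction and reflexive tensor powers}\label{sec2}

Throughout this section $(Y,B)$ is a $\QQ$-factorial dlt pair of dimension $n\geq2$, and $S$ is a component of $B$ with coefficient $1$. Then $S$ is normal, and
\[
(K_Y+B)|_S=K_S+\Delta,
\]
where the \emph{different} $\Delta$ is effective and $(S,\Delta)$ is log canonical \cite[Chapter 4]{Kol13}.

Let $\rho:\tilde Y\to Y$ be a log resolution. Put $\tilde B=B_{\tilde Y}$ and write
\[
K_{\tilde Y}+\tilde B=\rho^*(K_Y+B)+A,\qquad A\geq0.
\]
If $\tilde S$ is the strict transform of $S$, then $\Delta$ is the push-forward of $(\tilde B-A-\tilde S)|_{\tilde S}$. Let $\sigma:W\to\tilde Y$ be a Kawamata cover for which $\sigma^*A$ is also integral, and set $\cG=\Omega_\sigma(\tilde Y,\tilde B)$.

\subsection{A modification of the logarithmic differentials}
We first record a standard consequence of negative definiteness.

\begin{Lemma}\label{lemmax}
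Let $R$ be a two-dimensional excellent normal local domain. Let $T$ be a regular integral scheme, with a proper, surjective, generically finite morphism to $\Spec R$. Let $C_i$ be the curves in the closed fibre, and let $V$ be a vector bundle on $T$. Assume that no line bundle of positive degree on any $C_i$ has a non-zero map to $V|_{C_i}$. Then every section of $V$ over $T\setminus\bigcup C_i$ extends to $T$.
\end{Lemma}

\begin{proof}
Let $Z$ be the smallest effective divisor such that the given section extends to $V(Z)$. If $Z\neq0$, then $Z^2<0$, so $Z\cdot C_i<0$ for some component $C_i$ of $Z$. By minimality of $Z$, the section restricts to a non-zero map $\OO(-Z)|_{C_i}\to V|_{C_i}$. This contradicts the assumption.
\end{proof}

Fix a prime divisor $Q\subset S$, and let $\delta$ be its coefficient in $\Delta$. The ring $\OO_{Y,Q}$ has dimension two. We write $\tilde Y_Q$ and $W_Q$ for the base changes to $\Spec\OO_{Y,Q}$, and $\tilde Q\in\tilde Y_Q$ for the point of $\tilde S$ above $Q$. Let $t\in\OO_{Y,Q}$ be an equation of $rS$ for some $r>0$. Let $z_3,\dots,z_n\in\OO_{Y,Q}$ lift a transcendence basis of $\CC(Q)$.

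\begin{Lemma}\label{lemF}
On $W_Q$ the forms $dt/t,dz_3,\dots,dz_n$ span a trivial subbundle $\cN\subset\cG$ of rank $n-1$, so that $\cG/\cN\cong\det\cG$. Let $\cF\subseteq\cG$ be the preimage of $(\det\cG)(-\sigma^*A)$. Then the following hold.
\begin{enumerate}
\item $\cF$ is a vector bundle which agrees with $\cG$ outside the contracted curves of $W_Q$. It is an extension of $\OO((\rho\sigma)^*(K_Y+B))$ by $\OO^{n-1}$.
\item There is $y\in\OO_{\tilde Y,\tilde Q}$ which restricts to a uniformizer of $\OO_{S,Q}$ and such that, above $\tilde Q$, the bundle $\cF$ has the basis
\[
dt/t,\quad y^{-\delta}dy,\quad dz_3,\dots,dz_n.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
It is enough to check the first assertion above each closed point $w$ of $\tilde Y_Q$. Such a point lies on $\tilde S$ or on an exceptional curve. So we can choose regular parameters $y_1,y_2$ at $w$ with
\[
\tilde B=\{y_1=0\}+b\{y_2=0\},\qquad 0\leq b\leq1,
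\]
where $\{y_1=0\}$ is $\tilde S$ or an exceptional curve. The residue field of $w$ is finite over $\CC(z_3,\dots,z_n)$. Hence $dy_1,dy_2$ and the $dz_j$ are a basis of $\Omega_{\tilde Y}$ at $w$, and $dy_1/y_1,\ y_2^{-b}dy_2$ and the $dz_j$ are a basis of $\cG$ above $w$.

The function $t$ vanishes exactly on $\tilde S$ and on the exceptional curves. So $t=\varepsilon y_1^\alpha y_2^\beta$, where $\varepsilon$ is a unit, $\alpha>0$, and $\beta=0$ unless $b=1$. Thus $dt/t$ is a section of $\cG$. Its coefficient with respect to $dy_1/y_1$ is $\alpha+y_1\varepsilon^{-1}\partial\varepsilon/\partial y_1$, which is a unit. Therefore
\[
dt/t,\quad y_2^{-b}dy_2,\quad dz_3,\dots,dz_n
\]
is a basis of $\cG$ above $w$. This proves the first assertion, and (1) follows because $A\geq0$.

For (2) we take $w=\tilde Q$, $\{y_1=0\}=\tilde S$ and $y=y_2$. The map $\tilde S\to S$ is an isomorphism at $\tilde Q$, since $S$ is normal. Near $\tilde Q$ we have $A=a\{y=0\}$ for some $a\geq0$, and $\delta=b-a$. So we obtain a basis of $\cF$ by replacing $y^{-b}dy$ with $y^{a-b}dy=y^{-\delta}dy$.
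\end{proof}

For two transversal lines in the plane, a related splitting appears in \cite[Lemma 3.3]{Lan03}.

\subsection{Restriction of tensors to the boundary}
Let $\cE$ be the fibre of $\Omega_Y(\log S)$ at the generic point of $S$. It sits in the residue sequence
\begin{equation}\label{eqres}
0\to\Omega_{\CC(S)}\to\cE\xrightarrow{\ \res\ }\CC(S)\to0.
\end{equation}
Fix a rational function $s$ on $Y$ with $\ord_S(s)=1$. Let $\omega$ be a rational tensor of degree $m$, and put $\lambda=\nu_{S,1}(\omega)\in\mathbb Z$. Then $s^{-\lambda}\omega$ has a non-zero image $\bar\omega\in\cE^{\otimes m}$.

For $J\subseteq\{1,\dots,m\}$, let $\bar\omega_J$ be obtained from $\bar\omega$ by applying $\res$ to the factors indexed by $J$. Choose $J$ maximal with $\bar\omega_J\neq0$; it may be empty. Then $\eta=\bar\omega_J$ is killed by $\res$ in each of its remaining factors. So $\eta$ is a rational tensor on $S$, of degree $m-|J|$. We call it a \emph{leading coefficient} of $\omega$ along $S$. It is symmetric if $\omega$ is.

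\begin{Prop}\label{propadj}
Let $\eta$ be a leading coefficient of $\omega$ along $S$, and let $L=\Div_B\omega-\lambda\Div s$. Then $S$ is not a component of $L$, and
\[
\Div_\Delta\eta\geq L|_S.
\]
\end{Prop}

\begin{proof}
The first claim holds by the choice of $\lambda$. We compare the coefficients at a prime divisor $Q\subset S$, with the notation of Lemma \ref{lemF}. Since $Y$ is $\QQ$-factorial, there are $k>0$ and a rational function $\varphi$ with $kL=\Div\varphi$ on $\Spec\OO_{Y,Q}$. The tensor
\[
\omega'=\varphi^{-1}(s^{-\lambda}\omega)^{\otimes k}
\]
has $\Div_B\omega'=0$ on $\Spec\OO_{Y,Q}$. Hence it is a section of $\cF^{\otimes mk}$ outside the contracted curves of $W_Q$.

By Lemma \ref{lemF}(1), the bundle $\cF^{\otimes mk}$ is an iterated extension of line bundles of degree $0$ on each contracted curve. So Lemma \ref{lemmax} applies, and $\omega'$ is a section of $\cF^{\otimes mk}$ on all of $W_Q$.

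Write $\omega'=\sum c_Ie_I$, where $c_I\in\CC(Y)$ and the $e_I$ are the tensor products of $dt/t$, $dy$ and the $dz_j$. Let $l_I$ be the number of factors $dy$ in $e_I$. By Lemma \ref{lemF}(2) we have $\Div c_I+\delta l_I\{y=0\}\geq0$ near $\tilde Q$. Restricting to $\tilde S$ gives
\begin{equation}\label{eqcoeff}
\ord_Q(c_I|_S)+\delta l_I\geq0.
\end{equation}

Now apply $\res$ to the image of $\omega'$ in $\cE^{\otimes mk}$, in the positions given by $k$ copies of $J$. The result is $(\varphi|_S)^{-1}\eta^{\otimes k}$. We have $\res(dt/t)=r$ and $\res(dy)=\res(dz_j)=0$. So each coefficient of this tensor, with respect to $dy$ and the $dz_j$, is $r^{k|J|}c_I|_S$ for some $I$, and the number of factors $dy$ in the corresponding term is $l_I$. The functions $y,z_3,\dots,z_n$ are coordinates along $Q$ on $S$. Thus \eqref{eqcoeff} gives
\[
k\,\nu_{Q,\delta}(\eta)\geq\ord_Q(\varphi|_S),
\]
and the right hand side is $k$ times the coefficient of $Q$ in $L|_S$.
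\end{proof}

\section{Reflexive tensors on log canonical pairs}\label{sec3}

\subsection{Generalities on semipositivity and minimal models}
We need two results from birational geometry.

\begin{Theorem}[Campana--P\u{a}un, {\cite[Theorem 1.3]{CP19}}]\label{thmCP}
Let $(Z,\Gamma)$ be a pair with $Z$ smooth and projective and $\Gamma$ of simple normal crossing support. Assume that $K_Z+\Gamma$ is pseudoeffective. Then, for a suitable Kawamata cover $\pi$, every torsion-free quotient $\mathcal Q$ of a tensor power of $\Omega_\pi(Z,\Gamma)$ satisfies $c_1(\mathcal Q)\cdot\pi^*\gamma\geq0$ for all movable curve classes $\gamma$ on $Z$.
\end{Theorem}

A rational tensor $\eta$ of degree $m$ on $Z$ generates the saturated subsheaf $\OO(\pi^*\Div_\Gamma\eta)$ of $\Omega_\pi(Z,\Gamma)^{\otimes m}$. The first Chern class of this tensor power is a multiple of $\pi^*(K_Z+\Gamma)$. Applying the theorem to the quotient, we obtain
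\begin{equation}\label{eqCP}
(K_Z+\Gamma)\cdot\gamma=0\quad\Longrightarrow\quad\Div_\Gamma\eta\cdot\gamma\leq0.
\end{equation}

\begin{Theorem}[Birkar, {\cite[Theorem 1.8]{Bir12}}]\label{thmbirkar}
Let $f:Y\to X$ be a projective birational morphism of normal varieties, and let $(Y,B)$ be a $\QQ$-factorial dlt pair. Assume that $K_Y+B$ is $\QQ$-linearly equivalent over $X$ to an effective exceptional divisor $M$. Then a $(K_Y+B)$-minimal model program over $X$ with scaling of an ample divisor terminates, and it contracts every component of $M$.
\end{Theorem}

We will use a relative form of \eqref{eqCP}. Let $h:S\to T$ be a projective surjective morphism with $S$ normal and $\dim S>\dim T$, and fix a very ample linear system on $S$. Cut a general fibre of $h$ with $\dim S-\dim T-1$ general members of this system. We call a component $C$ of the result a \emph{general vertical curve}. Such curves move in a family that covers a dense subset of $S$, and they avoid any given closed subset of codimension two. In particular the intersection number of $C$ with a Weil divisor is defined, and it is non-negative for a given effective divisor.

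\begin{Lemma}\label{lemvertical}
Let $h:S\to T$ be as above, and let $(S,\Delta)$ be a log canonical pair such that $-(K_S+\Delta)$ is $h$-semiample. Let $\eta$ be a rational tensor on $S$. Then $\Div_\Delta\eta\cdot C\leq0$ for a general vertical curve $C$.
\end{Lemma}

\begin{proof}
We may assume that $T$ is affine, so that $-(K_S+\Delta)$ is semiample. For $k$ large and divisible, add to $\Delta$ the divisor $\frac1kH$, where $H\in|-k(K_S+\Delta)|$ is general. The pair stays log canonical, and $\Div_\Delta\eta\cdot C$ does not decrease by Remark \ref{remdiv}(2). So we may assume that $K_S+\Delta\sim_\QQ0$.

Let $\bar T$ be a projective closure of $T$. Choose a smooth projective variety $Z$ with a morphism $\bar h:Z\to\bar T$ such that $Z^\circ=\bar h^{-1}(T)$ is a log resolution of $(S,\Delta)$, and such that the closure $\Gamma_0$ of $\Delta_{Z^\circ}$ has simple normal crossing support. Then
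\[
K_Z+\Gamma_0\sim_\QQ F+V,
\]
where $F\geq0$ is the closure of a divisor that is exceptional over $S$, and $V$ is supported in $Z\setminus Z^\circ$.

If $T$ is a point, then $V=0$ and we set $\Gamma=\Gamma_0$. Otherwise, choose an effective very ample divisor $M$ on $\bar T$ with $\bar h^*M+V\geq0$, and set $\Gamma=\Gamma_0+\bar h^*M'$ for a general $M'\in|M|$. In both cases $\Gamma$ has simple normal crossing support and coefficients in $[0,1]$, and $K_Z+\Gamma$ is $\QQ$-linearly equivalent to an effective divisor.

A general vertical curve $C$ lies in the open set over which $Z^\circ\to S$ is an isomorphism. As a curve on $Z$ it is movable, and it is disjoint from $F$, $V$ and $\Gamma-\Gamma_0$. Hence $(K_Z+\Gamma)\cdot C=0$ and $\Div_\Gamma\eta\cdot C=\Div_\Delta\eta\cdot C$. We conclude by \eqref{eqCP}.
\end{proof}

\subsection{The extension theorem}
We first treat a single contraction.

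\begin{Prop}\label{propstep}
Let $g:Y\to X$ be a projective birational morphism of normal varieties. Let $(Y,B)$ be a $\QQ$-factorial dlt pair such that $-(K_Y+B)$ is $g$-semiample and every $g$-exceptional prime divisor has coefficient $1$ in $B$. If $\omega$ is a rational tensor with $g_*\Div_B\omega\geq0$, then $\Div_B\omega\geq0$.
\end{Prop}

\begin{proof}
Write $\Div_B\omega=P'-P$, where $P'$ and $P$ are effective and have no common component. Then $P$ is exceptional. Suppose that $P\neq0$, and let $d\leq n-2$ be the dimension of the image of its support.

Cut $Y$ with the pull-backs of $d$ general hyperplane sections of $X$, and with $n-2-d$ general hyperplane sections of $Y$. We obtain a normal surface $\Sigma$, which $g$ maps properly and birationally onto its image. The divisor $P|_\Sigma$ is effective, non-zero and contracted, so $(P|_\Sigma)^2<0$. Hence there are a component $S$ of $P$ and a component $C$ of $S\cap\Sigma$ with $P\cdot C<0$.

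The curve $C$ is a general vertical curve for $S\to g(S)$. Since $P$ has finitely many components, we may assume that $\Sigma$ is general with respect to the data attached below to each of them. As $S$ is not a component of $P'$, we have $P'\cdot C\geq0$. Therefore $\Div_B\omega\cdot C>0$.

The divisor $S$ has coefficient $1$ in $B$. Let $\Delta$ be the different on $S$, and let $\eta$ be a leading coefficient of $\omega$ along $S$. The divisor $L$ of Proposition \ref{propadj} differs from $\Div_B\omega$ by a principal divisor. So that proposition gives
\[
\Div_\Delta\eta\cdot C\geq L\cdot C=\Div_B\omega\cdot C>0.
\]
But $(S,\Delta)$ is log canonical, and $-(K_S+\Delta)=-(K_Y+B)|_S$ is semiample over $g(S)$. This contradicts Lemma \ref{lemvertical}.
\end{proof}

\begin{Theorem}\label{mainthm}
Tensors extend on every log canonical pair $(X,D)$.
\end{Theorem}

\begin{proof}
After replacing $X$ with an open subset, we are given a rational tensor $\omega$ with $\Div_D\omega\geq0$. Every exceptional divisor over $X$ appears on some projective log resolution $f:Y\to X$. So it is enough to show that $\Div_{D_Y}\omega\geq0$ for each such $Y$.

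The divisor $K_Y+D_Y-f^*(K_X+D)$ is effective and exceptional. By Theorem \ref{thmbirkar} there is a finite sequence of flips and divisorial contractions over $X$,
\[
Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_N,
\]
in which each $(Y_i,D_{Y_i})$ is $\QQ$-factorial and dlt, and $K_{Y_N}+D_{Y_N}$ is the pull-back of $K_X+D$. We prove that $\Div_{D_{Y_i}}\omega\geq0$ by descending induction on $i$.

For $i=N$ we apply Proposition \ref{propstep} to $Y_N\to X$. If $Y_i\dashrightarrow Y_{i+1}$ is a flip, the two pairs have the same prime divisors with the same coefficients, and there is nothing to prove. If it is a divisorial contraction, then $-(K_{Y_i}+D_{Y_i})$ is ample over $Y_{i+1}$. The contracted divisor is exceptional over $X$, so it has coefficient $1$. Thus Proposition \ref{propstep} applies to $Y_i\to Y_{i+1}$ and completes the induction.
\end{proof}

Together with Lemma \ref{lemdescent}, this proves the theorem stated in the introduction.

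\begin{Cor}\label{corchar}
Let $(X,D)$ be a pair such that $K_X+D$ is $\QQ$-Cartier. Then $(X,D)$ is log canonical if and only if tensors extend on it.
\end{Cor}

\begin{proof}
Assume that tensors extend. Let $\theta$ be a rational $n$-form. Locally on $X$ there are $r>0$ and a rational function $\varphi$ with $r(\Div\theta+D)=\Div\varphi$. By Remark \ref{remdiv}, the tensor $\omega=\varphi^{-1}\theta^{\otimes r}$ has $\Div_D\omega=0$ and $\nu_{E,1}(\omega)=r\,a(E)$ for every exceptional divisor $E$. Hence $a(E)\geq0$. The other implication is Theorem \ref{mainthm}.
\end{proof}

Symmetric tensors alone do not detect log canonicity in higher dimension.

\begin{Ex}\label{excone}
Let $n\geq3$, and let $X$ be the affine cone over a smooth hypersurface $S\subset\mathbb P^n$ of degree $e\geq n+2$. The blow-up $Y$ of the vertex is smooth, with exceptional divisor $S$ and normal bundle $\OO_S(-1)$. Since $a(S)=n+1-e<0$, the variety $X$ is not log canonical.

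Let $\omega$ be a symmetric tensor which is regular on a punctured neighbourhood of the vertex, and suppose that $\lambda=\nu_{S,1}(\omega)<0$. By Proposition \ref{propadj}, a leading coefficient of $\omega$ gives a non-zero section of $\Sym^j\Omega_S\otimes\OO_S(\lambda)$ for some $j\geq0$. This is impossible for $j=0$. It is also impossible for $j>0$, because a smooth hypersurface of dimension at least two has no non-zero symmetric differentials, by a theorem of Sakai \cite{Sak79}.

So $\lambda\geq0$. Theorem \ref{mainthm}, applied to $(Y,S)$, takes care of all other exceptional divisors. Thus symmetric tensors extend on $X$, and $X$ is $1$-log canonical for all squares by Lemma \ref{lemdescent}.
\end{Ex}

\begin{Cor}\label{corlanger}
Every log canonical pair is $1$-log canonical for all squares. The converse holds in dimension two and fails in every dimension $n\geq3$.
\end{Cor}

\begin{proof}
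Combine Theorem \ref{mainthm}, Lemma \ref{lemdescent} and Example \ref{excone}. The converse in dimension two is due to Langer \cite[Proposition 4.6]{Lan03}.
\end{proof}

As on a smooth variety, symmetric differentials now bound the degrees of curves.

\begin{Cor}
Let $X$ be a projective log canonical variety, $\mathcal L$ a line bundle, and $\omega$ a section of $(\Sym^m\Omega_X)^{**}\otimes\mathcal L^{-1}$. Let $h:C\to X$ be a morphism from a smooth projective curve of genus $g$, whose image meets the smooth locus. If $h^*\omega\neq0$, then
\[
\deg h^*\mathcal L\leq m\big(2g-2+\#h^{-1}(X_{\mathrm{sing}})\big).
\]
\end{Cor}

\begin{proof}
Let $f:Y\to X$ be a log resolution which is an isomorphism over the smooth locus. The map $h$ lifts to $Y$, and $\omega$ extends to a section of $\Sym^m\Omega_Y(\log E)\otimes f^*\mathcal L^{-1}$. So $h^*\omega$ is a non-zero section of $\OO_C(m(K_C+\Sigma))\otimes h^*\mathcal L^{-1}$, where $\Sigma$ is the reduced preimage of $X_{\mathrm{sing}}$.
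\end{proof}

\section{Orbifold Euler numbers of log canonical surface pairs}\label{sec4}

\subsection{Generalities on Euler numbers and normalized volumes}
Let $g:W\to X'$ be a resolution of a normal surface, let $x'\in X'$, and let $V$ be a vector bundle on $W$. Following Wahl \cite{Wah93}, set
\[
\chi(x',V)=\dim\big((g_*V)^{**}/g_*V\big)_{x'}+\dim(R^1g_*V)_{x'}.
\]
Let $c_1(x',V)$ be the $\QQ$-divisor supported on $g^{-1}(x')$ which has the same degree as $V$ on every curve of this fibre. If $V$ has rank two, Langer \cite[Definition 1.3]{Lan03} defines
\[
c_2(x',V)=\frac14c_1(x',V)^2+\frac34\liminf_{q\to\infty}\frac{\chi\big(x',\Sym^{2q}V\otimes(\det V)^{-q}\big)}{q^3}.
\]
We write $c_i(g,V)$ for the sum over all points $x'$. Wahl had given a different definition of $c_2$ and conjectured that it governs the growth of $\chi$. This was recently proved by Langer \cite{Lan26}, but we will not need it.

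We use one formal property, which follows from Riemann--Roch \cite[Definition--Proposition 1.7]{Lan03}. If $W$ is projective, and if $V$ and $V'$ have rank two and agree outside the exceptional curves, then
\begin{equation}\label{eqc2}
c_2(g,V)-c_2(g,V')=c_2(V)-c_2(V').
\end{equation}

\begin{Def}[Langer, \cite{Lan03}]
Let $(X,D)$ be a surface pair and $x\in X$. After shrinking $X$, choose a log resolution $\tilde Y\to X$ which is an isomorphism exactly outside $x$. Let $\sigma:W\to\tilde Y$ be a Kawamata cover, and let $g:W\to X'$ be the birational part of the Stein factorization of $W\to X$. The \emph{local orbifold Euler number} is
\[
\eorb(x;X,D)=-\frac{c_2\big(g,\Omega_\sigma(\tilde Y,D_{\tilde Y})\big)}{\deg\sigma}.
\]
It does not depend on the choices \cite[3.2]{Lan03}.
\end{Def}

\begin{Lemma}\label{lemss}
Let $V$ have rank two. If the exceptional curves of $g$ are smooth and $V$ is semistable on each of them, then $c_2(g,V)=\frac14c_1(g,V)^2$.
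\end{Lemma}

\begin{proof}
In characteristic zero, symmetric powers of semistable bundles are semistable. So $V_q=\Sym^{2q}V\otimes(\det V)^{-q}$ is semistable of degree $0$ on every exceptional curve $C$. By Lemma \ref{lemmax}, the sheaf $g_*V_q$ is reflexive.

Choose an effective exceptional divisor $Z$ with $Z\cdot C<0$ for all $C$. Fix a chain of effective divisors from $0$ to $Z$, adding one curve at a time. It gives a filtration of $\OO_{lZ}$ with quotients $\OO_C(-jZ-Z')$, where $0\leq j<l$ and $Z'$ runs through the chain.

The bundle $V_q(-jZ-Z')|_C$ is semistable. Its slope is independent of $q$ and tends to infinity with $j$. So its $H^1$ vanishes for $j\geq j_0$, with $j_0$ independent of $q$. For $j<j_0$ the dimension of $H^1$ is at most a constant times the rank $2q+1$, by Serre duality and the bound $h^0\leq\operatorname{rank}\cdot\max(0,\mu+1)$ for a semistable bundle of slope $\mu$. The theorem on formal functions gives $\dim R^1g_*V_q=O(q)$. Hence the limit inferior in the definition of $c_2$ is $0$.
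\end{proof}

For a klt surface pair, the \emph{normalized volume} $\hvol(x,X,D)$ is the infimum of $a(v)^2\,\mathrm{vol}(v)$ over the real valuations $v$ centred at $x$. Here $a(v)$ is the log discrepancy; see \cite{LLX20}.

A \emph{Koll\'ar component} over $x$ is the exceptional curve $S$ of a projective birational morphism $Y\to X$, which is an isomorphism outside $x$, such that $S$ is irreducible and $(Y,D_Y)$ is plt near $S$. Then $S\cong\mathbb P^1$, and the different $\Delta=\sum\delta_QQ$ satisfies $\delta_Q<1$ and $\deg\Delta<2$. The pair $(S,\Delta)$ is K-semistable if and only if
\begin{equation}\label{eqtroyanov}
2\delta_Q\leq\deg\Delta\quad\text{for all }Q\in S;
\end{equation}
see \cite[Introduction]{Li18}.

\begin{Theorem}[Li--Liu--Xu, Li--Xu]\label{thmLX}
Let $(X,D)$ be a klt surface pair and $x\in X$. Then there is a Koll\'ar component $S$ over $x$ which satisfies \eqref{eqtroyanov}, and $\hvol(x,X,D)=-a(S)^2S^2$.
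\end{Theorem}

Indeed, for a surface pair with rational coefficients the valuation which minimizes the normalized volume is divisorial \cite[Section 4]{LLX20}. A divisorial minimizer is a K-semistable Koll\'ar component \cite[Theorem 1.2]{LX20}, and its volume is $-S^2$.

\subsection{Orbifold Euler numbers and normalized volumes}
Let $(X,D)$ be a log canonical surface pair. We shrink $X$ so that the pair has simple normal crossings outside $x$. We choose a projective birational morphism $\mu:Y\to X$, which is an isomorphism outside $x$, as follows.
\begin{enumerate}
\item[(a)] If $(X,D)$ is klt at $x$, then $\mu$ extracts a Koll\'ar component satisfying \eqref{eqtroyanov}.
\item[(b)] Otherwise $Y$ is the last model $Y_N$ in the proof of Theorem \ref{mainthm}.
\end{enumerate}
In both cases $(Y,B)$, with $B=D_Y$, is $\QQ$-factorial and dlt. Write
\[
K_Y+B=\mu^*(K_X+D)+A_0.
\]
Then $A_0=a(S)S$ in case (a), and $A_0=0$ in case (b).

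Every point of $\mu^{-1}(x)$ lies on a component of $B$ with coefficient $1$. This is clear if $\mu^{-1}(x)$ is a curve. If not, then $\mu$ is an isomorphism and $(X,D)$ is dlt but not klt at $x$, so the claim holds again.

Let $\rho:\tilde Y\to Y$ be a log resolution which modifies only points of $\mu^{-1}(x)$. If $\mu^{-1}(x)$ is a curve, we take $\rho$ to be an isomorphism over the simple normal crossing locus of $(Y,B)$. This locus contains the points where two components of coefficient $1$ meet. If $\mu$ is an isomorphism, we require that $\rho$ is not one.

Let $\sigma$, $W$, $A$ and $\cG$ be as in Section \ref{sec2}. For each of the finitely many points $Q$ over which $\rho$ is not an isomorphism, we modify $\cG$ along the fibre over $Q$ as in Lemma \ref{lemF}. This gives a vector bundle $\cF\subseteq\cG$ on $W$ with
\[
\det\cF=\OO\big((\rho\sigma)^*(K_Y+B)\big).
\]

\begin{Prop}\label{propss}
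The bundle $\cF$ is semistable on every exceptional curve of $g:W\to X'$.
\end{Prop}

\begin{proof}
On a curve which is contracted in $Y$, the bundle $\cF$ is an extension of two line bundles of degree $0$, by Lemma \ref{lemF}(1). Such an extension is semistable.

Any other exceptional curve $S'$ is a Galois cover $\tau:S'\to S$ of a $\mu$-exceptional curve $S$. The generic fibre of $\cF|_{S'}$ is $\CC(S')\otimes_{\CC(S)}\cE$, with $\cE$ as in \eqref{eqres}. For $Q\in S$, let $t_Q$ be a local equation of $rS$ at $Q$, and let $e_Q\in\cE$ be the class of $\frac1r\,dt_Q/t_Q$. It has residue $1$. By Lemma \ref{lemF}(2), the bundle $\cF|_{S'}$ has the basis
\begin{equation}\label{eqbasis}
e_Q,\quad y^{-\delta_Q}dy
\end{equation}
above $Q$, where $y$ is a uniformizer of $S$ at $Q$. So the residue gives an exact sequence
\[
0\to\OO_{S'}\big(\tau^*(K_S+\Delta)\big)\to\cF|_{S'}\to\OO_{S'}\to0.
\]
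In case (b) we have $\deg(K_S+\Delta)=(K_Y+B)\cdot S=0$, and we are done.

In case (a) put $d=\deg(K_S+\Delta)=\deg\Delta-2<0$. The slope of $\cF|_{S'}$ is $\frac d2\deg\tau$. Suppose that this bundle is not semistable, and let $\mathcal M$ be its maximal destabilizing line bundle. By uniqueness, $\mathcal M$ is invariant under the Galois group of $\tau$. So it is generically spanned by an element $e\in\cE$. It is not the kernel of the residue, since $d<d/2$. Thus we may assume that $\res e=1$.

Write $e=e_Q+\beta_Q$, where $\beta_Q$ is a rational $1$-form on $S$, and let $n_Q\geq0$ be the order of the pole of $\beta_Q$ at $Q$. From \eqref{eqbasis} and $0\leq\delta_Q<1$ we get
\begin{equation}\label{eqdegM}
\deg\mathcal M=-\deg\tau\sum_{n_Q\geq1}(n_Q-\delta_Q).
\end{equation}

We claim that this sum is not empty. Let $s$ be a rational function on $Y$ with $\ord_S(s)=1$, and write $e=ds/s+\beta$ with $\beta\in\Omega_{\CC(S)}$. Then
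\[
\beta_Q=\beta+\frac1r\,d\log\big((s^r/t_Q)|_S\big).
\]
So the residue of $\beta_Q$ at $Q$ is the residue of $\beta$ plus the coefficient of $Q$ in $(\Div s-S)|_S$. By the residue theorem,
\[
\sum_Q\res_Q\beta_Q=(\Div s-S)\cdot S=-S^2\neq0.
\]
Hence $n_Q\geq1$ for some $Q$, as claimed.

For this $Q$, formulas \eqref{eqdegM} and \eqref{eqtroyanov} give
\[
\frac{\deg\mathcal M}{\deg\tau}\leq\delta_Q-1\leq\frac{\deg\Delta}2-1=\frac d2.
\]
So $\mathcal M$ does not destabilize, which is a contradiction.
\end{proof}

For cones, the semistability of this extension was proved by Li \cite{Li18} with K\"ahler--Einstein metrics.

\begin{Theorem}\label{thmeuler}
Let $(X,D)$ be a log canonical surface pair and $x\in X$. If $(X,D)$ is klt at $x$, then
\[
\eorb(x;X,D)=\tfrac14\hvol(x,X,D).
\]
Otherwise $\eorb(x;X,D)=0$.
\end{Theorem}

\begin{proof}
Extend $\cG$ to a vector bundle on a smooth compactification of $W$, and extend $\cF$ so that it agrees with $\cG$ outside the exceptional curves. By construction $\cG/\cF\cong\det\cG/\det\cF$. Hence
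\[
[\cG]-[\det\cG]=[\cF]-[\det\cF]
\]
in the Grothendieck group. The degree two part of the Chern character of $[V]-[\det V]$ is $-c_2(V)$. So $c_2(\cG)=c_2(\cF)$, and \eqref{eqc2} gives $c_2(g,\cG)=c_2(g,\cF)$.

We have $c_1(g,\cF)=(\rho\sigma)^*A_0$. By Proposition \ref{propss} and Lemma \ref{lemss},
\begin{equation}\label{eqfinal}
\eorb(x;X,D)=-\frac{c_1(g,\cF)^2}{4\deg\sigma}=-\frac{A_0^2}4.
\end{equation}
In case (b) this is $0$. In case (a) it is $-\frac14a(S)^2S^2$, and we take $S$ as in Theorem \ref{thmLX}.
\end{proof}

\begin{Cor}
The local orbifold Euler number of a log canonical surface pair is rational. It is positive if and only if the pair is klt at the given point.
\end{Cor}

This confirms Langer's expectation \cite[Introduction]{Lan03} that the Euler number first vanishes at the log canonical threshold. Formula \eqref{eqfinal} is also easy to evaluate for pairs which are not cones.

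\begin{Ex}
Let $C\subset\CC^2$ be a branch parametrized by $t\mapsto(t^a,t^b+\text{higher terms})$, where $a<b$ and $a\nmid b$. Put $e=\gcd(a,b)$, and let $\frac1a-\frac1b\leq\alpha<\frac1a+\frac1b$. The blow-up with weights $(a/e,b/e)$ extracts a Koll\'ar component $S$ of $(\CC^2,\alpha C)$. Its different has the three coefficients
\[
1-\frac ea,\qquad 1-\frac eb,\qquad e\alpha,
\]
and they satisfy \eqref{eqtroyanov}. We have $a(S)=(a+b-ab\alpha)/e$ and $S^2=-e^2/ab$. Therefore
\[
\eorb(0;\CC^2,\alpha C)=\frac{(a+b-ab\alpha)^2}{4ab},
\]
whatever the higher Puiseux pairs of $C$ are.
\end{Ex}

For the singularity $\CC^2/\pm1$, every symmetric differential extends already if the exceptional curve is given the coefficient $\frac12$ instead of $1$. This suggests a refinement of Theorem \ref{mainthm}.

\begin{Que}
Let $(X,D)$ be klt and let $E$ be an exceptional divisor over $X$. Is there $b<1$ such that $\nu_{E,b}(\omega)\geq0$ for all rational tensors $\omega$, of all degrees, with $\Div_D\omega\geq0$?
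\end{Que}

\end{document}
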